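# Unramified extensions of random function fields of degree $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $n\ge 3$. We determine the distribution of the Galois group of the maximal unramified extension of a random degree $n$ extension of $\mathbf F_q(t)$ with squarefree discriminant, as $q$ and the genus tend to infinity independently. Every prime other than the characteristic is allowed, so the result covers the primes dividing $n!$ and non-solvable quotients. The limit is explicit and does not depend on $n$. The proof includes a parity law for local systems with coefficients of characteristic $2$.

## 1. Introduction

This paper concerns the non-abelian Cohen–Lenstra problem: how is $\mathrm{Gal}(K^{\mathrm{un}}/K)$ distributed when $K$ is a random global field? The known answers omit the primes dividing the order of the Galois group of $K$. For a typical field of degree $n$ that group is $S_n$. They therefore see only quotients of order prime to $n!$, all of which are solvable. We remove this restriction for function fields of degree $n\geq 3$.

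Let $q$ be a power of a prime $p>n$. Let $\mathcal F_{n,g}(q)$ be the set of isomorphism classes of degree $n$ extensions $K/\mathbf F_q(t)$ with constant field $\mathbf F_q$, genus $g$ and squarefree discriminant, in which $\infty$ splits completely.

Fix a finite set $S$ of primes with $p\notin S$. Let $\Gamma_K$ be the quotient of $\mathrm{Gal}(K^{\mathrm{un}}/K)$ in which the geometric part is replaced by its pro-$S$ completion. It is the inverse limit of canonical quotients $\Gamma_K^{(k)}$, each an extension of $\widehat{\mathbf Z}$ by a finite group (§2.1).

> **Theorem** (see Theorem 2.2). Fix $n\ge3$, $S$ and $k$. Choose $K$ uniformly from $\mathcal F_{n,g}(q)$, and let $q$ and $g$ tend to infinity in any manner. For every $G$ with $G=G^{(k)}$,
> $$\mathrm{Prob}\big(\Gamma_K^{(k)}\cong G\big)=\frac{M(G)}{|\mathrm{Aut}\,G|}\ \prod_V p_V\ \sum_{\tau}\ \prod_E e^{-\lambda_E(\tau)}+o(1),$$
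> and the main terms add up to $1$.

Here $V$ and $E$ run over finite lists of simple modules and non-abelian extensions of $G$. The sum is over the classes $\tau$ in a twisted third homology group of $G$ that are consistent with Poincaré duality and with a parity law. All the factors are defined in §2.

### 1.1. Random curves and random mapping tori

The same distribution governs the fundamental group of a random genus $g$ curve over $\mathbf F_q$, when $q$ is large in terms of $g$. Setting $q=1$ in the formula gives the distribution for a random $3$-manifold fibred over the circle. Both statements are in Theorem 2.3.

### 1.2. The strategy of the proof

In §3 we count surjections onto $G$ with a given class $\tau$, on average, for a Haar-random Frobenius. There are then three steps.

- **(A)** These averages grow too fast to determine a distribution. The missing information is the parity of $\dim H^1(\Gamma_K,V)$ for certain symplectic modules $V$. In §4 we show that $\tau$ determines this parity.
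- **(B)** In §5 we show that $\mathcal F_{n,g}(q)$ has the same averages up to $O(q^{-1/2})$, uniformly in $g$. The covering that records $\tau$ is dominated by an ordinary Hurwitz space, for a group independent of $g$, so homological stability applies to it.
- **(C)** In §6 we pass from averages to probabilities. The quotients $\Gamma^{(k)}$ are chosen so that, among extensions with abelian kernel, only the split ones have to be counted.

### 1.3. Discussion

**1.3.1. Earlier work.** The function field form of the Cohen–Lenstra problem [CL] goes back to Friedman and Washington [FW]. Achter [Ac] found the distribution of class groups of random curves for large $q$. Non-abelian versions were developed by Boston, Bush and Hajir [BBH], by Liu, Wood and Zureick-Brown [LWZ], and by Liu [Li]. Wood [W] studied moments for quadratic fields, including at groups of even order. Landesman and Levy [LL], extending [EVW], computed the moments of [LWZ, Li] for fixed large $q$.

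The closest result is that of Sawin and Wood [SW2]. For Galois extensions of $\mathbf F_q(t)$ with a fixed group $\Delta$, they determine the distribution of the prime-to-$q|\Delta|$ part of the unramified Galois group split at $\infty$. In their theorem the discriminant tends to infinity first, and then $q$. They allow every $\Delta$, whereas we treat the degree $n$ fields with group $S_n$ and drop the coprimality to $n!$.

Several ideas in our proof come from other papers. Refining moments by a fundamental class, and using parity to restore uniqueness, are ideas of Sawin and Wood [SW1, SW2]. Our formula has the shape of theirs for the random Heegaard splittings of Dunfield and Thurston [DT]. In step (A) we carry an identity from mapping tori to curves by comparing two characters of a monodromy group and then changing the genus. That technique is due to Abdurrahman and Venkatesh [AV, §5].

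**1.3.2. Extensions split at infinity.** Let $K^\sharp$ be the maximal unramified pro-$S$ extension of $K$ split at $\infty$. It is the analogue of the corresponding extension of a totally real number field. Theorem 2.2 also shows that the Frobenius elements at the $n$ infinite places become independent and uniform. So in the limit $\mathrm{Gal}(K^\sharp/K)$ is the quotient of our random group by $n$ random elements of degree one. Here is a special case.

**Corollary 1.1.** Let $q,g\to\infty$ with $p>\max(n,k)$. The probability that $K\in\mathcal F_{n,g}(q)$ has no nontrivial unramified Galois extension of degree $\le k$ split at $\infty$ is
$$\prod_{\substack{\ell\le k\\ \ell\nmid q-1}}\prod_{j\ge n}(1-\ell^{-j})\ \prod_{\substack{\ell\le k\\ \ell\mid q-1}}\prod_{j\ge n}(1+\ell^{-j})^{-1}\ \prod_{N}\exp\Big(-\frac{|H_2(N,\mathbf Z)[q-1]|}{|N|^{n}\,|\mathrm{Out}\,N|}\Big)+o(1).$$
Here $\ell$ runs over primes and $N$ over non-abelian simple groups of order $\le k$.

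**1.3.3. Which groups occur.** For large $q$, the main term in the theorem is nonzero exactly when $G$ arises from some curve of genus $\geq 2$ over $\mathbf F_q$ (§6.5). This has a consequence for $3$-manifolds, fibred or not.

**Corollary 1.2.** Let $Y$ be a closed oriented $3$-manifold with positive first Betti number, and let $k\ge1$. There is a smooth projective curve over a finite field whose fundamental group has the same quotients of order $\le k$ as $\pi_1Y$.

**1.3.4. What is not proved.** For fixed $q$ we do not obtain an exact limit as $g\to\infty$. We obtain an estimate, valid for all large $g$, whose error tends to $0$ with $1/q$. We prove nothing about the $p$-part or about number fields.

### 1.4. Notation

Throughout, $q$ is either $1$ or a prime power prime to $S$. A *graded group* is a profinite group $\Gamma$ with a surjection $\deg:\Gamma\to\widehat{\mathbf Z}$ whose kernel $\Gamma^0$ is pro-$S$. We put $\Gamma^1=\deg^{-1}(1)$. Surjections and automorphisms of graded groups preserve degree. The letters $G,H,E$ denote graded groups whose degree zero part is finite.

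Curves are smooth, projective and geometrically connected unless we say otherwise. A curve $X/\mathbf F_q$ gives a graded group $\Gamma_X$ as above, with arithmetic Frobenius in degree $1$.

Let $\Lambda=\bigoplus_{\ell\in S}\mathbf Q_\ell/\mathbf Z_\ell$, on which an element of degree $d$ acts by $q^d$. Simple modules are finite and have characteristic in $S$. We write $V^*=\mathrm{Hom}(V,\Lambda)$.

## 2. The limiting distribution

### 2.1. Levels

A *minimal extension* of $G$ is a surjection $H\to G$ whose kernel is a minimal normal subgroup of $H$. Its *size* is the order of the kernel. There are finitely many of each size, since $H$ is determined by $H^0$ and one automorphism.

Put $\Gamma^{(0)}=\widehat{\mathbf Z}$. Let $\Gamma^{(k)}$ be the smallest quotient of $\Gamma$ that dominates $\Gamma^{(k-1)}$ and every quotient of $\Gamma$ that is a minimal extension of $\Gamma^{(k-1)}$ of size $\le k$.

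The order of $(\Gamma^{(k)})^0$ is bounded in terms of $k$ and the number of generators of $\Gamma$. Induction along a chief series shows that every quotient of $\Gamma$ of order $\le k$ factors through $\Gamma^{(2k)}$. We say $G$ has *level $k$* if $G=G^{(k)}$.

**Lemma 2.1.** Let $G$ have level $k$. A surjection $\varphi:\Gamma\to G$ identifies $G$ with $\Gamma^{(k)}$ if and only if it has no surjective lift to $G\times_{G^{(k-1)}}H$, for any minimal extension $H$ of $G^{(k-1)}$ of size $\le k$.

*Proof.* If $G=\Gamma^{(k)}$, then $G^{(k-1)}=\Gamma^{(k-1)}$ and any such quotient $H$ factors through $G$. So no lift is surjective.

Otherwise let $j\le k$ be least with $\Gamma^{(j)}\ne G^{(j)}$. Some quotient $H'$ of $\Gamma$, minimal over $G^{(j-1)}$ and of size $\le j$, does not factor through $G$. By minimality $\Gamma$ maps onto $G\times_{G^{(j-1)}}H'$. Take for $H$ the pullback of $H'$ to $G^{(k-1)}$. ∎

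### 2.2. Orientations

Since $\widehat{\mathbf Z}$ has cohomological dimension one, there are exact sequences
$$0\to H^{i-1}(G^0,\Lambda)_G\to H^i(G,\Lambda)\to H^i(G^0,\Lambda)^G\to0.\tag{2.1}$$
An *orientation* of $G$ is an element of the finite group $O(G)=\mathrm{Hom}(H^3(G,\Lambda),\mathbf Q/\mathbf Z)$. Put
$$M(G)=|G^0|\,/\,|H^3(G^0,\Lambda)^G|.$$

### 2.3. Critical modules

Let $V$ be a simple $G$-module of characteristic $\ell$. Put $\kappa=\mathrm{End}_G(V)$ and $Q=|\kappa|$, and let $\mathrm{tr}$ be the trace of $\kappa/\mathbf F_\ell$. Set
$$b(G,V)=\dim_\kappa H^1(G,V)-\dim_\kappa H^0(G,V).$$

Let $t(V)$ be the number of pairings $V\times V\to\Lambda$ that arise as the commutator pairing of a $G$-equivariant central extension
$$0\to\Lambda\to\mathcal H\to V\to0.\tag{2.2}$$
These pairings lie in $\mathrm{Hom}_G(V,V^*)$. Hence $t(V)\le Q$, and $t(V)=1$ unless $V\cong V^*$. We call $V$ *critical* if $t(V)=Q$.

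Suppose $V$ is critical, and fix an extension (2.2) with nonzero commutator pairing $\omega_0$. For every $\mu\in\kappa$ the pairing $\omega_0(\mu v,v')$ is alternating, so it equals $\omega_0(v,\mu v')$. Therefore $\omega_0=\frac1\ell\mathrm{tr}\circ\omega$ for a nondegenerate alternating $\kappa$-bilinear form $\omega$, which $G$ scales by $q^{\deg}$.

It follows that $V^{G^0}=0$. Otherwise $G$ would act through $\widehat{\mathbf Z}$, and $V$ would be a line over $\kappa$.

We attach to $V$ a homomorphism $\varepsilon_V:O(G)\to\mathbf Z/2$. For odd $\ell$ it is zero. For $\ell=2$, choose:

- the preimage $P\subset G$ of a Sylow $2$-subgroup of the image of $G$ in $\mathrm{GL}(V)$;
- a $P$-stable Lagrangian $\kappa$-subspace $L\subset V$;
- an element $\theta\in\kappa$ of trace $1$.

The preimage of $L$ in $\mathcal H$ is abelian. It is an extension of $P$-modules that splits as a group, so it has a class $w\in H^1(P,\mathrm{Hom}(L,\Lambda))=H^1(P,V/L)$. Let $\partial w\in H^2(P,L)$ be its coboundary. Define
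$$c_V=\mathrm{cor}_P^G\ \mathrm{tr}\big(\theta\,\omega(\partial w\cup w)\big)\in H^3(G,\mathbf F_2),\qquad \varepsilon_V(\tau)=2\tau(c_V),$$
where $\mathbf F_2$ is identified with $\Lambda[2]$. Proposition 3.3 and Theorem 4.1 will show that $\varepsilon_V$ is independent of the choices.

### 2.4. The main theorem

Let $G$ have level $k$. Let $\mathcal V$ be the set of isomorphism classes of simple $G^{(k-1)}$-modules of order $\le k$, regarded as $G$-modules. An orientation $\tau$ is *admissible* if the following hold for every $V\in\mathcal V$.

- **(O1)** $b(G,V)=b(G,V^*)$.
- **(O2)** For each nonzero $a$ in the image of $H^2(G^{(k-1)},V)\to H^2(G,V)$, there is $a'\in H^1(G,V^*)$ with $\tau(a\cup a')\ne0$.
- **(O3)** If $V$ is critical, then $b(G,V)\equiv\varepsilon_V(\tau)\pmod 2$.

Let $\mathcal V_0\subset\mathcal V$ contain one member of each set $\{V,V^*\}$. Put
$$p_V=\begin{cases}\prod_{j\ge1}(1-Q^{-j})& V\not\cong V^*,\\ \prod_{j\ge1}(1+t(V)Q^{-j})^{-1}& V\cong V^*\text{ not critical},\\ \prod_{j\ge1}(1+Q^{-j})^{-1}& V\text{ critical}.\end{cases}$$

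Consider the minimal extensions of $G^{(k-1)}$ of size $\le k$ with non-abelian kernel. Let $\mathcal E$ be the set of their pullbacks to $G$, up to isomorphism over $G$. For $E\in\mathcal E$ with kernel $N$, put
$$\lambda_E(\tau)=\frac{|N|\,|H^2(N,\Lambda)^G|}{|\mathrm{Aut}_G(E)|}$$
if $\tau$ vanishes on the kernel of $H^3(G,\Lambda)\to H^3(E,\Lambda)$, and $\lambda_E(\tau)=0$ otherwise. Here $\mathrm{Aut}_G(E)$ is the group of automorphisms inducing the identity on $G$. Finally, set
$$\mu_q^{(k)}(G)=\frac{M(G)}{|\mathrm{Aut}\,G|}\prod_{V\in\mathcal V_0}p_V\sum_{\tau\text{ admissible}}\ \prod_{E\in\mathcal E}e^{-\lambda_E(\tau)}.\tag{2.3}$$

For fixed $G$ and $k$, *all these data depend only on $q$ modulo a fixed product of powers of primes in $S$.* Indeed, any $H$ contains a copy of $\widehat{\mathbf Z}$ of index $|H^0|$. So any multiple $a$ of $|H^0|$ kills $H^2(H,\Lambda)$ and $H^3(H,\Lambda)$, and the latter is the image of $H^3(H,\Lambda[a])\to H^3(H,\Lambda[a^2])$. Also, (2.2) is recovered from its subgroup of elements of order dividing $\ell^2$.

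For $K\in\mathcal F_{n,g}(q)$, order the infinite places at random. Let $\gamma_j\in\Gamma_K^1$ be a random conjugate of a Frobenius element at the $j$th place, chosen independently for each $j$.

**Theorem 2.2.** The numbers (2.3) form a probability distribution on the groups of level $k$. Fix $n\ge3$, $S$ and $k$, and let $q,g\to\infty$ in any manner with $p>n$. Then the total variation distance between the following two laws tends to $0$:

- the law of $(\Gamma_K^{(k)};\gamma_1,\dots,\gamma_n)$, for $K$ uniform in $\mathcal F_{n,g}(q)$;
- the law of $(G;x_1,\dots,x_n)$, where $G$ has law $\mu_q^{(k)}$ and the $x_j$ are independent and uniform in $G^1$.

**Theorem 2.3.** Fix $S$ and $k$.

(a) Let $X$ be a random genus $g$ curve over $\mathbf F_q$, weighted by $1/|\mathrm{Aut}\,X|$. There is a function $q_0$ such that, as $g\to\infty$ with $q\ge q_0(g)$, the distance from the law of $\Gamma_X^{(k)}$ to $\mu_q^{(k)}$ tends to $0$.

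(b) Fix a finite generating set, containing $1$, for each mapping class group. Let $\Gamma$ be the graded group of the mapping torus of a random word. As the word length and then the genus tend to infinity, the law of $\Gamma^{(k)}$ tends to $\mu_1^{(k)}$.

## 3. A random Frobenius

In this section we count oriented surjections when Frobenius is distributed according to Haar measure.

### 3.1. Setup

Let $\pi_g$ be the fundamental group of a closed oriented surface of genus $g\ge2$, and let $\Pi$ be its pro-$S$ completion. The two groups have the same cohomology with coefficients in any $S$-torsion $\Pi$-module.

For $q>1$, lifting to characteristic zero identifies $\Pi$ with the geometric pro-$S$ fundamental group of a curve. We fix roots of unity in $\overline{\mathbf F}_q$ by reduction from $\mathbf C$, so that these identifications respect fundamental classes.

Let $\mathcal A\subset\mathrm{Aut}(\Pi)\times\widehat{\mathbf Z}$ be the image of $\pi_1(\mathcal M_{g,1}/\mathbf F_q)$, and let $\mathcal A^d$ be its part of degree $d$. By [DM, Theorem 5.13], $\mathcal A^0$ is the closure of the group $\mathrm{Aut}^+(\pi_g)$ of orientation-preserving automorphisms. For $q=1$ we take this as the definition of $\mathcal A^0$, and put $\mathcal A=\mathcal A^0\times\widehat{\mathbf Z}$.

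An element of $\mathcal A^d$ multiplies the fundamental class by $q^d$. Hence $\mathcal A$ acts trivially on $H^2(\Pi,\Lambda)\subset\mathbf Q/\mathbf Z$.

For $\alpha\in\mathcal A^1$ put $\Gamma_\alpha=\Pi\rtimes_\alpha\widehat{\mathbf Z}$. Every $\Gamma_X$ with $X$ of genus $g$ has this form. There is a trace $\int:H^3(\Gamma_\alpha,\Lambda)=H^2(\Pi,\Lambda)\to\mathbf Q/\mathbf Z$, under which $H^i(\Gamma_\alpha,V)$ and $H^{3-i}(\Gamma_\alpha,V^*)$ are dual. Euler characteristics vanish, so
$$b(\Gamma_\alpha,V)=b(\Gamma_\alpha,V^*).\tag{3.1}$$
A surjection $\varphi:\Gamma_\alpha\to G$ defines the orientation $\tau_\varphi(c)=\int\varphi^*c$.

For a surjection $\psi:\Pi\to G^0$, put
$$\mathcal G(\psi)=\{(\alpha,x)\in\mathrm{Aut}(\Pi)\times G:\ (\alpha,\deg x)\in\mathcal A,\ \ \psi\alpha=x\psi x^{-1}\}.$$
Its elements of degree one correspond to the surjections $\Gamma_\alpha\to G$ extending $\psi$.

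Pull classes back along $\Pi\rtimes\mathcal G(\psi)\to G$, and apply the Hochschild–Serre map from $H^3$ to $H^1(\mathcal G(\psi),H^2(\Pi,\Lambda))$. This gives a continuous homomorphism
$$T:\mathcal G(\psi)\to O(G),$$
compatible with conjugation. By naturality, $T$ equals $\tau_\varphi$ on an element of degree one. On an element coming from a mapping torus, or from a pointed curve over $\mathbf F_{q^m}$, it is integration over that mapping torus or curve.

### 3.2. Two facts about large genus

**Lemma 3.1** (Livingston [Lv]; Dunfield–Thurston [DT, Theorem 6.25]). Let $J$ be a finite group. For $g$ large in terms of $J$, the image of the fundamental class gives a bijection from the $\mathrm{Aut}^+(\pi_g)$-orbits of surjections $\pi_g\to J$ to $H_2(J,\mathbf Z)$.

We call this image the *class* of the surjection.

**Lemma 3.2.** Let $g$ be large in terms of $J$, let $\psi:\pi_g\to J$ be onto, and let $z\in H_3(J,\mathbf Z)$. There is $f\in\mathrm{Aut}^+(\pi_g)$ with $\psi f=\psi$ whose mapping torus represents $z$. Here $\pi_g\rtimes_f\mathbf Z\to J$ is taken to be trivial on $\mathbf Z$.

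*Proof.* Represent $z$ by a closed connected oriented $3$-manifold $Y$ with a map to $BJ$. Write $Y$ as an open book with connected binding, page $\Sigma$ and monodromy $f$. The induced map $\pi_1\Sigma\to J$ is fixed by $f$.

Let $\Sigma_z$ be the double of $\Sigma$, carrying this map on both halves. It is null-homologous in $BJ$. Extend $f$ by the identity on the second half.

The mapping torus of this extension is the union of the mapping tori of $f$ and of $\mathrm{id}_\Sigma$, with opposite orientations. Capping off each with the same solid torus shows that its class is $[Y]-[Y_0]$, where $Y_0$ is the open book with trivial monodromy. Since $\pi_1Y_0$ is free, $[Y_0]=0$.

Now form the connected sum of all the $\Sigma_z$, along discs in their second halves. Add a surface of large genus carrying a surjection with the same class as $\psi$. The resulting surjection satisfies the lemma, and it is equivalent to $\psi$ by Lemma 3.1. ∎

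### 3.3. The moments

**Proposition 3.3.** Let $g$ be large in terms of $G^0$, let $\tau\in O(G)$, and let $\alpha\in\mathcal A^1$ be Haar-random. The expected number of surjections $\varphi:\Gamma_\alpha\to G$ with $\tau_\varphi=\tau$ is $M(G)$.

*Proof.* A surjection is a pair $(\psi,x)$ with $\psi:\Pi\to G^0$ onto, $x\in G^1$ and $\psi\alpha=x\psi x^{-1}$. Fix $x$, for which there are $|G^0|$ choices.

The restriction of $\tau$ to the subgroup $H^2(G^0,\Lambda)_G$ in (2.1) is the pairing with a unique $h\in H_2(G^0,\mathbf Z)$. This class satisfies $x_*h=qh$. If $\tau_\varphi=\tau$, then $\psi$ lies in the orbit $\Omega$ of surjections of class $h$.

For $\psi\in\Omega$, the surjections $\psi\alpha$ and $x\psi x^{-1}$ have the same class. By Lemma 3.1 they coincide with probability $1/|\Omega|$. Conditionally on this event, $\alpha$ is uniform in a coset of the stabilizer of $\psi$ in $\mathcal A^0$.

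By Lemma 3.2, $T$ maps that stabilizer onto the dual of $H^3(G^0,\Lambda)^G$. So $\tau_\varphi$ is uniform among the $|H^3(G^0,\Lambda)^G|$ orientations that restrict to $h$. Summing over $\psi$ and $x$ gives $M(G)$. ∎

## 4. Proof of Theorem 2.2: step (A)

We now prove the parity law.

**Theorem 4.1.** Let $g\ge2$ and $\alpha\in\mathcal A^1$. For every surjection $\varphi:\Gamma_\alpha\to G$ and every critical $G$-module $V$,
$$b(\Gamma_\alpha,V)\equiv\varepsilon_V(\tau_\varphi)\pmod 2.$$

Let $\psi=\varphi|_\Pi$, and let $\eta\in\mathcal G=\mathcal G(\psi)$ be the element corresponding to $\varphi$. The space $W=H^1(\Pi,V)$ has the even dimension $(2g-2)\dim_\kappa V$. Cup product and $\omega$ give it a nondegenerate symmetric form, which $\mathcal G$ preserves. Inflation and restriction give
$$b(\Gamma_\alpha,V)=\dim_\kappa W^\eta\equiv\mathrm{rank}(\eta-1)\pmod 2.$$

### 4.1. Odd characteristic

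For odd $\ell$ we have $\det\eta=(-1)^{\mathrm{rank}(\eta-1)}$.

Suppose $q>1$. Frobenius elements of curves are dense in $\mathcal G$, by the Chebotarev theorem. Each has determinant $1$, because an everywhere unramified symplectic local system has root number $1$. This follows from Deligne's product formula [D1, Theorem 7.11]; see [AV, §§3.3–3.4].

Suppose $q=1$. By density we may assume that $\eta$ comes from a mapping torus. Then we apply [SW1, Theorem 1.1(3)]: on a closed oriented $3$-manifold, an irreducible symplectic local system of odd characteristic has even-dimensional $H^1$.

For the rest of this section $\ell=2$.

### 4.2. The Dickson invariant

Consider any finite-dimensional $\kappa$-vector space $W$ with a nondegenerate symmetric form $\langle\ ,\ \rangle$ and a function $\nu:W\to\mathbf Q/\mathbf Z$ satisfying
$$\nu(a+a')-\nu(a)-\nu(a')=\tfrac12\mathrm{tr}\langle a,a'\rangle.\tag{4.1}$$
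For a linear automorphism $F$ preserving $\nu$, put $D(F)=\mathrm{rank}(F-1)\bmod 2$.

**Lemma 4.2.**

(a) $D$ is a homomorphism.

(b) If $I$ is an $F$-stable subspace on which $\nu$ vanishes, then $D(F)=D(F|_{I^\perp/I})$.

(c) Suppose $J=J^\perp$ is $F$-stable, and $\nu(a)=\frac12\mathrm{tr}\langle a,z\rangle$ for all $a\in J$. Then $D(F)=\langle Fz-z,z\rangle$.

*Proof.* Give $W\oplus W$ the function $\tilde\nu=\nu\oplus(-\nu)$. Call a subspace of half dimension *Lagrangian* if $\tilde\nu$ vanishes on it.

There is a vector $v\in W\oplus W$ with $\langle a,a\rangle=\langle a,v\rangle^2$ for all $a$. Every Lagrangian lies in $v^\perp$, and so contains $v$. For $a\in v^\perp$, the function $\mu\mapsto\tilde\nu(\mu a)$ on $\kappa$ is additive. It therefore equals $\frac12\mathrm{tr}(\mu^2\nu_\kappa(a))$ for a unique $\nu_\kappa(a)\in\kappa$.

This $\nu_\kappa$ is a nondegenerate quadratic form on $v^\perp/\kappa v$, and Lagrangians give maximal totally singular subspaces for it. Such subspaces fall into two families. Hence
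$$d(\mathcal L,\mathcal L')=\dim\mathcal L/(\mathcal L\cap\mathcal L')\bmod 2$$
satisfies $d(\mathcal L,\mathcal L'')=d(\mathcal L,\mathcal L')+d(\mathcal L',\mathcal L'')$.

It follows that $d(\mathcal L,(1\times F)\mathcal L)$ is independent of $\mathcal L$ and is a homomorphism in $F$. The diagonal gives the value $D(F)$, which proves (a). The Lagrangian $\{(a,a')\in I^\perp\times I^\perp:a-a'\in I\}$ gives (b).

For (c), put $U=(W/J)^F$ and $\beta(x,y)=\langle Fx-x,y\rangle$ on $U$. The class of $z$ lies in $U$. Since $J_F$ is dual to $U$, the snake lemma gives $\dim W^F=2\dim U-\mathrm{rank}\,\beta$. So $D(F)\equiv\mathrm{rank}\,\beta$.

Expanding $\langle Fx,Fy\rangle=\langle x,y\rangle$ shows that $\beta$ is symmetric. Expanding $\nu(F\mu x)=\nu(\mu x)$ gives $\mathrm{tr}(\mu\beta(x,z))=\mathrm{tr}(\mu^2\beta(x,x))$ for all $\mu$. Thus $\beta(x,x)=\beta(x,z)^2$.

If $\beta$ is alternating, its rank is even and $\beta(z,z)=0$. Otherwise its nondegenerate quotient has an orthonormal basis, and $z$ is the sum of the basis vectors. In both cases $\beta(z,z)\equiv\mathrm{rank}\,\beta$. ∎

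### 4.3. The Sylow covering

Let $Y$ be a curve over an extension of $\mathbf F_q$, or the mapping torus of an orientation-preserving homeomorphism of a closed surface. Let $\overline Y$ be the geometric curve or the fibre, and let $F$ be Frobenius or the monodromy. Suppose given $\pi_1Y\to G$, under which $\Lambda$ becomes the sheaf of $S$-primary roots of unity in the first case and is constant in the second.

The connecting map of (2.2) is a function
$$\nu:H^1(\overline Y,V)\to H^2(\overline Y,\Lambda)\subset\mathbf Q/\mathbf Z.$$
It satisfies (4.1) by a theorem of Zarhin [Z]; see also [PR]. Put
$$s(Y)=D(F),\qquad \delta(Y)=s(Y)-\int_Yc_V\ \in\mathbf Z/2,$$
and extend both additively to disjoint unions. Note that $s(Y)\equiv\dim H^1(Y,V)-\dim H^0(Y,V)$.

**Lemma 4.3.** Let $Y'\to Y$ be the covering defined by the $G$-set $G/P$. Then $s(Y')=\int_Yc_V$ and $\delta(Y')=0$.

*Proof.* Let $Z$ be a component of $Y'$, regarded in the arithmetic case as a curve over its field of constants. Its monodromy lies in $P$. Let $J$ be the image of $H^1(\overline Z,L)$ in $H^1(\overline Z,V)$. Poincaré duality gives $J=J^\perp$.

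By the definition of $w$, we have $\nu(a)=\frac12\mathrm{tr}\int_{\overline Z}\omega(a\cup w)$ for $a\in H^1(\overline Z,L)$. So $w$ annihilates the kernel of $H^1(\overline Z,L)\to J$. By duality, $w|_{\overline Z}$ lifts to a class $z\in H^1(\overline Z,V)$, and Lemma 4.2(c) applies to any such lift.

Compute the cohomology of $Z$ from the cone of $F-1$ on cochains of $\overline Z$. Then $w$ is represented by a pair $(w_1,w_0)$ with $dw_0=(F-1)w_1$. Lift $w_1$ to a cocycle $z$ and $w_0$ to a cochain $z_0$, both with values in $V$.

The class $\partial w$ is represented by $(0,\,Fz-z-dz_0)$. Therefore
$$\int_Z\omega(\partial w\cup w)=\langle Fz-z,z\rangle=s(Z).$$
Multiplying by $\theta$, taking traces and summing over $Z$ gives the first assertion. The second follows because $[G:P]$ is odd. ∎

### 4.4. Mapping tori

**Lemma 4.4.** If $Y$ is a mapping torus, then $\delta(Y)=0$.

*Proof.* The elements of $\mathcal H$ of order dividing $4$ form the Heisenberg extension of $V$ by $\mathbf Z/4$. Its automorphisms that fix $\mathbf Z/4$ and act $\kappa$-linearly on $V$ form the affine symplectic group $\mathrm{ASp}_\kappa(V)$. The group $\pi_1Y$ maps to it.

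By [SW1, Theorem 1.1(4)], there is a class $c\in H^3(\mathrm{ASp}_\kappa(V),\mathbf F_2)$ with the following property. For any closed oriented $3$-manifold whose fundamental group maps to $\mathrm{ASp}_\kappa(V)$ and acts irreducibly on $V$, one has $\dim H^1\equiv\int c$.

A connected sum with $S^1\times S^2$ changes $\dim H^1-\dim H^0$ by the even number $\dim V$, and does not change $\int c$. Such sums can make the action irreducible. So $s=\int c$ holds for $Y$ and for each component of $Y'$. Hence $s(Y')=s(Y)$, and Lemma 4.3 finishes the proof. ∎

By Lemma 4.2(a), the formula $\delta(\eta)=D(\eta)-\varepsilon_V(T(\eta))$ defines a continuous homomorphism $\mathcal G(\psi)\to\mathbf Z/2$. It equals $\delta(Y)$ when $\eta$ comes from $Y$.

If $q=1$, mapping tori are dense in $\mathcal G(\psi)$, and Theorem 4.1 follows. If $q>1$, they are dense in the part of degree zero. Together with Lemma 3.1, this gives:

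> $(*)$ On each $\mathcal G(\psi)$, the value of $\delta$ depends only on the degree. In large genus, it depends only on the degree, the genus and the class of $\psi$.

### 4.5. Sums of curves

**Lemma 4.5.** Let $X_1,\dots,X_r$ be pointed curves over $\mathbf F_{q^m}$, with $r\le q^m$, whose genera $g_j$ have sum $g'\ge2$. Let $\varphi_j:\pi_1X_j\to G$ send the Frobenius at the marked point to one and the same element $x$ of degree $m$. Suppose the geometric images lie in $G^0$, with equality for $j=1$.

Then in genus $g'$ there are a surjection $\psi'$ of class $\sum_j(\varphi_j)_*[\overline X_j]$ and an element $\eta'\in\mathcal G(\psi')$ of degree $m$ with $\delta(\eta')=\sum_j\delta(X_j)$.

*Proof.* Attach the $X_j$ at their marked points to distinct rational points of $\mathbf P^1$, obtaining a nodal curve $X_0$. Map $\pi_1(\mathbf P^1_{\mathbf F_{q^m}})$ to $G$ by $x$. This map and the $\varphi_j$ glue to a homomorphism $\pi_1X_0\to G$.

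Smooth $X_0$ over $\mathbf F_{q^m}[[u]]$, with a section through another rational point of $\mathbf P^1$. The homomorphism extends to the total space. The generic fibre, together with a lift of Frobenius to the Galois group of $\mathbf F_{q^m}((u))$, defines $\psi'$ and $\eta'$.

Specialization on $H^2$ adds the traces over the components. So the class of $\psi'$ and the integral of $c_V$ are the sums of those of the $X_j$.

It remains to treat $D$. Let $W'$ be $H^1$ of the geometric generic fibre with coefficients in $V$, and let $W_j=H^1(\overline X_j,V)$. The space $W_0=H^1(\overline X_0,V)$ injects into $W'$ and maps onto $\bigoplus_{j\ge 1}W_j$. Call the kernel of this last map $I$. On $W_0$ the function $\nu$ is pulled back from $\bigoplus W_j$. Hence $\nu|_I=0$ and $W_0\subset I^\perp$.

Put $v=\dim V$ and $a_j=\dim H^0(\overline X_j,V)$. Since $V^{G^0}=0$, Mayer–Vietoris gives $\dim I=(r-1)v-\sum a_j$. Also $\dim W'=(2g'-2)v$ and $\dim W_j=(2g_j-2)v+2a_j$. Thus $\dim W'=\sum\dim W_j+2\dim I$, and so $W_0=I^\perp$. Now apply Lemma 4.2(b). ∎

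### 4.6. Conclusion of the argument

The group $\mathcal G$ maps onto $\widehat{\mathbf Z}$ and has open image in $\mathcal A$. By Lang–Weil, for all large $m$ it contains an element of degree $m$ coming from a pointed curve $X$ over $\mathbf F_{q^m}$. Take $m$ odd. By $(*)$, it is enough to prove that $\delta(X)=0$.

Let $x\in G$ be the image of the Frobenius at the marked point. After replacing $m$ by a large odd multiple, we may assume that $x$ acts on $G/P$ with order a power of $2$.

Put $d=[G:P]$, and let $r$ be the number of $G^0$-orbits on $G/P$. These orbits have the same odd size, and $G$ permutes them through a cyclic group of odd order $r$. So $x$ preserves each orbit and fixes a point in it.

The covering $X'$ of Lemma 4.3 is therefore a union of curves $X'_1,\dots,X'_r$, each with a rational point above the marked point. Their genera add up to $d(g-1)+r$. Their classes add up to $dh$, where $h$ is the class of $\psi$.

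Let $C$ be an elliptic curve over $\mathbf F_{q^m}$, with $\pi_1C\to G$ geometrically trivial and sending Frobenius to $x$. For a large integer $a$, apply Lemma 4.5 to the following two lists:

- $X,X'_1,\dots,X'_r$, and $d-r+2a$ copies of $C$;
- $d+1$ copies of $X$, and $2a$ copies of $C$.

Both have total genus $(d+1)g+2a$ and total class $(d+1)h$. By $(*)$ they have the same value of $\delta$. Since $d-r$ and $d+1$ are even, this says that $\delta(X)+\delta(X')=0$. Lemma 4.3 gives $\delta(X')=0$, and Theorem 4.1 follows. ∎

## 5. Proof of Theorem 2.2: step (B)

In this section we prove the following estimate.

**Proposition 5.1.** Fix $n\ge3$ and $G$, and let $g$ and $q$ be large in terms of them, with $p>n$. Let $\tau\in O(G)$ and $x_1,\dots,x_n\in G^1$. For $K$ uniform in $\mathcal F_{n,g}(q)$, the expected number of surjections $\varphi:\Gamma_K\to G$ with $\tau_\varphi=\tau$ and $\varphi(\gamma_j)=x_j$ for all $j$ is
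$$M(G)\,|G^0|^{-n}+O(q^{-1/2}).$$
The implied constant depends only on $n$ and $G$.

### 5.1. The Hurwitz scheme and its monodromy

Put $r=2g+2n-2$. Let $B$ parametrize connected, simply branched, degree $n$ covers of $\mathbf P^1$ with $r$ branch points in $\mathbf A^1$ and an ordering of the fibre above $\infty$. Over $\mathbf Z[1/n!]$ it is finite étale over the configuration space of $r$ points in $\mathbf A^1$, and its geometric fibres are connected [Fu]. Each $K\in\mathcal F_{n,g}(q)$ gives exactly $n!$ points of $B(\mathbf F_q)$.

A finite étale cover of this configuration space over the Witt vectors of $\overline{\mathbf F}_q$ has the same Betti numbers in characteristics $0$ and $p$. This follows from [EVW, Proposition 7.7]. So the next two lemmas may be proved over $\mathbf C$.

**Lemma 5.2.** The monodromy of $B(\mathbf C)$ is the whole pure mapping class group of a genus $g$ surface with $n$ marked points.

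*Proof.* Berstein and Edmonds [BE, §4] show that, for a simple covering of the sphere of degree $\ge3$, every mapping class of the covering surface is represented by the lift of a homeomorphism of the sphere.

For a given covering, the choices of a non-branch point $\infty$, an ordering of its fibre and an affine coordinate form a connected space. Hence $\pi_1B(\mathbf C)$ maps onto the mapping class group of the unmarked surface.

By the Birman exact sequence, it remains to push each marked point along arbitrary loops. Since $B(\mathbf C)$ is connected, we may start from any covering. Take a simply branched covering $X'$ of degree $n-1$ and genus $g$. Attach one more sheet by slitting it and a sheet of $X'$ along a short arc, and gluing crosswise.

The new sheet is a disc containing one marked point, which may carry any label. Move the slit along a loop in $X'$ that avoids the fibres above $\infty$ and above the branch points. This is a loop in $B(\mathbf C)$, and it pushes that marked point along the given loop. ∎

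### 5.2. Betti numbers

Write $\overline B=B_{\overline{\mathbf F}_q}$. Let $J$ be a finite $S$-group. Let $\mathcal P_J$ be the permutation representation of $\pi_1\overline B$ on the connected $J$-torsors over the curve that are trivialized at all $n$ marked points. Coefficients are $\lambda$-adic, for a prime $\lambda\ne p$.

**Lemma 5.3.** There is a constant $C=C(n,J)$ such that $\dim H^i(\overline B,\mathcal P_J)\le C^{i+1}$ for all $i$ and $g$.

*Proof.* We describe these torsors by a wreath product, as Biggers and Fried [BF] do for cyclic $J$.

For $i\ne j$ and $a\in J$, let $\rho_{ij}(a)$ be the involution of $\{1,\dots,n\}\times J$ that exchanges $(i,y)$ with $(j,ay)$ and fixes the other sheets. Let $\mathfrak c$ be the set of these involutions. It is closed under conjugation, so it is a finite rack. For distinct $i,j,l$ we have
$$\rho_{jl}(a')\,\rho_{ij}(a)\,\rho_{jl}(a')=\rho_{il}(a'a).\tag{5.1}$$
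Since $n\ge3$, this shows that $\mathfrak c$ is a single conjugacy class in the group it generates.

The covering of $B(\mathbf C)$ defined by $\mathcal P_J$ is a union of components of the Hurwitz space of $r$-tuples in $\mathfrak c$. We claim that each tuple which occurs generates $\mathfrak c$ under conjugation.

Let $A_{ij}$ be the set of $a$ for which $\rho_{ij}(a)$ is so generated. These sets are nonempty because the degree $n$ cover is connected. We have $A_{ji}=A_{ij}^{-1}$, and (5.1) gives $A_{jl}A_{ij}\subset A_{il}$. After changing trivializations we may assume $1\in A_{1j}$ for all $j$. Then all the $A_{ij}$ equal one subgroup of $J$. That subgroup is $J$, because the torsor is connected. This proves the claim.

Our covering is thus a union of components of the space $\mathrm{CHur}^{\mathfrak c}_r$ of generating tuples. By [LL, Theorem 1.4.1], there are constants $I_0,I_1$, depending only on $\mathfrak c$, such that $H_i(\mathrm{CHur}^{\mathfrak c}_r,\mathbf Z)$ is independent of $r$ for $r>I_1i+I_0$. For any $r'$, the Betti numbers of $\mathrm{CHur}^{\mathfrak c}_{r'}$ are at most $(2|\mathfrak c|)^{r'}$ [EVW, Proposition 2.5]. Applying this with $r'\le I_1i+I_0+1$ proves the lemma. ∎

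### 5.3. Conclusion of the argument

Let $\pi=\pi_1(B_{\mathbf F_q})$. The marked points give sections $s_1,\dots,s_n$ of the extension of $\pi$ by $\Pi$. The first section defines a map $\sigma\mapsto(\alpha_\sigma,\deg\sigma)$ from $\pi$ to $\mathcal A$.

For $x\in G^1$, let $\sigma\in\pi$ act on surjections $\psi:\Pi\to G^0$ by
$$\psi\mapsto x^{\deg\sigma}(\psi\alpha_\sigma^{-1})x^{-\deg\sigma}.$$
The stabilizer $\pi_\psi$ maps to $\mathcal G(\psi)$. So we obtain $\varphi:\Pi\rtimes\pi_\psi\to G$ and a homomorphism
$$\Theta_\psi:\pi_\psi\to O(G)\times G^n,\qquad\sigma\mapsto\big(T(\sigma),\varphi(s_1\sigma),\dots,\varphi(s_n\sigma)\big).$$

Let $\xi$ be a representation of $O(G)\times G^n$ with finite image. Let $R$ be the sum of the representations $\mathrm{Ind}_{\pi_\psi}^\pi(\xi\circ\Theta_\psi)$, over all $x$ and all orbits of $\psi$. For $\sigma$ of degree one,
$$\mathrm{trace}(\sigma|R)=\sum_{\varphi:\Gamma_{\alpha_\sigma}\twoheadrightarrow G}\mathrm{trace}\,\xi\big(\tau_\varphi,\varphi(s_1\sigma),\dots,\varphi(s_n\sigma)\big).\tag{5.2}$$

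> *Claim.* For large $g$ we have $\dim H^i(\overline B,R)\le C^{i+1}$, where $C$ depends only on $n$, $G$ and $\dim\xi$.

For each $h\in H_2(G^0,\mathbf Z)$, choose a surjection of class $h$ onto $G^0$ from the pro-$S$ surface group of some fixed genus. That group has no $H^3$. So the surjection factors through a finite $S$-group $J_h$ for which $H^3(G^0,\Lambda)\to H^3(J_h,\Lambda)$ is zero. By construction, $h$ lifts to $H_2(J_h,\mathbf Z)$.

Lemma 3.1, applied to $J_h$ and to $G^0$, shows that in large genus every $\psi$ of class $h$ lifts to a surjection onto $J_h$. Trivialize the resulting $J_h$-torsor at the marked points, and let $U\subset\pi_1\overline B$ be its stabilizer.

For $\sigma\in U$ we have $\varphi(s_j\sigma)=1$ for all $j$. We also have $T(\sigma)=0$, because $\Pi\rtimes U\to G$ factors through $J_h$. So $\Theta_\psi$ is trivial on $U$.

By Frobenius reciprocity, the summand of $R|_{\pi_1\overline B}$ belonging to the geometric orbit of $\psi$ embeds in $\dim\xi$ copies of $\mathcal P_{J_h}$. By Lemmas 3.1 and 5.2, there are $|G^0|\,|H_2(G^0,\mathbf Z)|$ such summands. The Claim now follows from Lemma 5.3.

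The Claim applies equally to the dual of $R$. We use the Grothendieck–Lefschetz formula, Poincaré duality and Deligne's bounds [D2]. They show that $q^{-r}$ times the sum of (5.2) over the Frobenius elements of $B(\mathbf F_q)$ equals the Haar average of (5.2) over the degree one coset of $\pi$, with error at most
$$\sum_{i\ge1}C^{i+1}q^{-i/2}=O(q^{-1/2}).$$
In the same way, $|B(\mathbf F_q)|=q^r(1+O(q^{-1/2}))$.

Let $\sigma$ be Haar-random of degree one. By Lemma 5.2, the group $\Gamma_{\alpha_\sigma}$ with its trace is distributed as in Proposition 3.3. Given that group, the elements $s_j\sigma$ are independent and uniform of degree one.

Finally, the count in Proposition 5.1, averaged over conjugates of the $\gamma_j$, is a bounded linear combination of functions (5.2). Proposition 3.3 evaluates its Haar average as $M(G)|G^0|^{-n}$. ∎

## 6. Proof of Theorem 2.2: step (C)

### 6.1. A moment problem

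For integers $e,a\ge0$ put $[e]_a=\prod_{j=0}^{a-1}(Q^e-Q^j)$. This is the number of surjections $\kappa^e\to\kappa^a$. We use the following laws for a nonnegative integer $e$.

1. For an integer $u\ge0$, the Cohen–Lenstra law [CL]. It has $\mathbf E[e]_a=Q^{-ua}$, and its mass at $0$ is $\prod_{j>u}(1-Q^{-j})$.
2. For $0<t<Q$, the law with generating function $\prod_{j\ge1}\frac{1+tzQ^{-j}}{1+tQ^{-j}}$. The $Q$-binomial theorem gives $\mathbf E[e]_a=t^aQ^{a(a-1)/2}$.
3. The same law for $t=Q$, conditioned on a prescribed parity of $e$. The generating function vanishes at every $z=-Q^a$ with $a\geq 0$. So conditioning doubles the surviving masses and leaves the moments unchanged.
4. The Poisson law of mean $\lambda\ge0$. Its factorial moments are $\lambda^a$.

The first three families contain the laws of fixed spaces in finite classical groups found by Rudvalis and Shinoda. The use of parity in a moment problem of this kind goes back to Heath-Brown [HB].

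**Lemma 6.1.** Consider a sequence of finite measures on $\mathbf Z_{\ge0}^s$. Suppose their mixed moments converge to $c$ times those of a product of laws of types 1–4. Suppose also that each coordinate of type 3 always has its prescribed parity. Then the measures converge pointwise to $c$ times that product law.

*Proof.* Bounded moments give tightness and uniform integrability. So it suffices to show that the limiting moments and the parities determine the measure.

First take $s=1$. The Poisson case is classical. In the other cases, let $f(z)$ be the difference of the generating functions of two solutions. It is entire and vanishes at $1,Q,Q^2,\dots$.

Put $t=1$ in case 1. We have $\mathbf EQ^{ae}\le\prod_{j<a}(1+tQ^j)$, so $f=O(t^aQ^{a(a-1)/2})$ on $|z|=Q^a$. By Cauchy–Schwarz, $f=O(t^aQ^{a^2/2})$ on $|z|=Q^{a+1/2}$.

On the latter circle, $f_0(z)=\prod_{j\ge0}(1-zQ^{-j})$ has absolute value $\gg Q^{(a+1)^2/2}$. Hence the entire function $f/f_0$ is $O((t/Q)^a)$ there.

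If $t<Q$, this forces $f=0$. If $t=Q$, it makes $f$ a constant multiple of $f_0$. But $f$ is then even or odd, so $f(-1)=0$, whereas $f_0(-1)\ne0$. Again $f=0$.

For general $s$, weight the measure by a product of moment functions of the last $s-1$ coordinates, and apply the case $s=1$ to the first coordinate. This determines the moments of each slice on which the first coordinate is fixed. Induction on $s$ finishes the proof. ∎

### 6.2. The event that $\Gamma^{(k)}=G$

Let $G$ have level $k$, and let $\varphi:\Gamma=\Gamma_\alpha\to G$ be a surjection. For $V\in\mathcal V$ put
$$e_V=\dim_\kappa H^1(\Gamma,V)-\dim_\kappa H^1(G,V)=b(\Gamma,V)-b(G,V).$$
For $E\in\mathcal E$, let $f_E$ be the number of quotients of $\Gamma$ that are isomorphic to $E$ over $G$.

**Lemma 6.2.** The map $\varphi$ identifies $G$ with $\Gamma^{(k)}$ if and only if $\tau_\varphi$ is admissible and $e_V=f_E=0$ for all $V\in\mathcal V_0$ and $E\in\mathcal E$.

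*Proof.* We go through the extensions in Lemma 2.1. Those with non-abelian kernel give the conditions $f_E=0$.

The split extensions $V\rtimes G$ give $e_V=0$ for all $V\in\mathcal V$. By (3.1), this is equivalent to (O1) together with $e_V=0$ for $V\in\mathcal V_0$. Assume it. Then (O3) holds by Theorem 4.1.

A non-split extension has a class $a$ as in (O2), and any lift to it is surjective. A lift exists exactly when $a$ dies in $H^2(\Gamma,V)$. By duality, this happens exactly when $a$ pairs trivially with $H^1(\Gamma,V^*)=H^1(G,V^*)$. So the remaining condition is (O2). ∎

### 6.3. The mixed moments

Fix an admissible $\tau$ and integers $a_V,a_E\ge0$, for $V\in\mathcal V_0$ and $E\in\mathcal E$. Let $H$ be the fibre product over $G$ of the groups $V^{a_V}\rtimes G$ and of $a_E$ copies of each $E$. Let $A$ be the kernel of $H\to G$.

A lift of $\varphi$ to $V^a\rtimes G$ is an $a$-tuple of cocycles. It is surjective exactly when they are linearly independent modulo $Z^1(G,V)$, a group of order $|V|Q^{b(G,V)}$. By Goursat's lemma, the number of surjective lifts of $\varphi$ to $H$ is therefore
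$$\prod_V\big(|V|Q^{b(G,V)}\big)^{a_V}[e_V]_{a_V}\ \prod_E|\mathrm{Aut}_G(E)|^{a_E}\,(f_E)_{a_E},\tag{6.1}$$
where $(f)_a=f(f-1)\cdots(f-a+1)$.

**Lemma 6.3.** Put $\iota_V=1$ if $V\cong V^*$, and $\iota_V=0$ otherwise. Then
$$\frac{M(H)}{M(G)}\,\#\{\tau'\in O(H):\tau'\mapsto\tau\}=\prod_V\big(|V|Q^{b(G,V)}t(V)\big)^{a_V}Q^{\iota_V\binom{a_V}2}\prod_E\big(|\mathrm{Aut}_G(E)|\lambda_E(\tau)\big)^{a_E}.$$

*Proof.* Omitted coefficients are $\Lambda$. The relative cohomology groups $R^i$ of $H\to G$ fit in an exact sequence
$$0\to H^1(G)\to H^1(H)\to R^2\to H^2(G)\to H^2(H)\to R^3\to H^3(G)\to H^3(H).$$
Let $I$ be the image of the last map, and put $u_i(G)=|H^i(G^0)^G|$ for $i\geq1$.

By (2.1), the cokernel on $H^1$ has order $u_1(H)/u_1(G)$. Likewise $|H^2|=u_1u_2$ and $|H^3|=u_2u_3$, for both $G$ and $H$. Counting orders in the sequence gives $|R^3|/|R^2|=u_2(H)u_3(G)/|I|$.

The orientation $\tau$ lifts exactly when it kills the image of $R^3$, and it then has $|H^3(H)|/|I|$ lifts. So the left side of the lemma is $|A|\,|R^3|/|R^2|$ if $\tau$ kills that image, and $0$ otherwise.

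The Hochschild–Serre spectral sequence gives $R^2=\mathrm{Hom}(A,\Lambda)^G$ and an exact sequence
$$0\to H^1(G,\mathrm{Hom}(A,\Lambda))\to R^3\to H^2(A)^G\xrightarrow{d_2}H^2(G,\mathrm{Hom}(A,\Lambda)).$$
Distinct members of $\mathcal V_0$ admit no nonzero invariant pairing, and the non-abelian kernels are perfect. By the Künneth formula, $R^2$ and $R^3$ are thus the direct sums of the corresponding groups for each $V^{a_V}\rtimes G$ and each copy of an $E$.

For a copy of $E$ we have $R^2=0$ and $R^3=H^2(N)^G$. This gives the stated factor, including the condition on $\tau$.

For $V^a\rtimes G$ the map $R^3\to H^3(G)$ vanishes, because the extension splits. Moreover
$$|R^3|/|R^2|=Q^{a\,b(G,V^*)}\,|\ker d_2|.$$
Since $\Lambda$ is divisible, $H^2(V^a)$ is the group of alternating pairings on $V^a$. The kernel of $d_2$ consists of those that come from equivariant central extensions.

An invariant pairing between two different copies of $V$ is itself an invariant cocycle, so it always comes from such an extension. Thus only the restrictions to the $a$ copies are constrained, and $|\ker d_2|=t(V)^aQ^{\iota_V\binom a2}$. By (O1) we obtain the stated factor. ∎

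### 6.4. Conclusion of the argument

Consider a sequence of random groups $\Gamma=\Gamma_\alpha$, with $n\ge0$ marked elements $\gamma_j$ of degree one. Assume that $q$ converges in $\prod_{\ell\in S}\mathbf Z_\ell^\times$ along the sequence. For each $G$, the data of §2 are then eventually constant. Assume also that, for every $G$, the expectations in Proposition 5.1 tend to $M(G)|G^0|^{-n}$.

Fix $G$ of level $k$, an admissible $\tau$, and $x_1,\dots,x_n\in G^1$. Define a finite measure on tuples $(e_V,f_E)$ as follows. The mass of a tuple is the expected number of surjections $\varphi$ that give this tuple and satisfy $\tau_\varphi=\tau$ and $\varphi(\gamma_j)=x_j$.

Apply the assumption to the group $H$ of §6.3. Sum over the lifts of $\tau$ and over the $|A|^n$ lifts of $(x_j)$. By (6.1) and Lemma 6.3, the mixed moments of our measure tend to
$$M(G)|G^0|^{-n}\prod_Vt(V)^{a_V}Q^{\iota_V\binom{a_V}2}\prod_E\lambda_E(\tau)^{a_E}.$$
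For critical $V$, the integer $e_V$ is always even, by Theorem 4.1 and (O3). So Lemma 6.1 applies, and the mass at the origin tends to
$$M(G)|G^0|^{-n}\prod_Vp_V\prod_Ee^{-\lambda_E(\tau)}.$$

This limit does not depend on the $x_j$. When $\Gamma^{(k)}\cong G$, there are exactly $|\mathrm{Aut}\,G|$ identifications of the two groups. Lemma 6.2 now shows that the law of $(\Gamma^{(k)};\gamma_1,\dots,\gamma_n)$ converges pointwise to the law described in Theorem 2.2.

No mass escapes, by induction on $k$. If $\Gamma^{(k-1)}\cong G'$, the order of $(\Gamma^{(k)})^0$ is bounded in terms of the numbers of surjections from $\Gamma$ to the finitely many minimal extensions of $G'$ of size $\le k$. Those numbers have bounded expectation, so Markov's inequality gives tightness. The limit is therefore a probability measure, and the convergence is in total variation.

Apply this first with $n=0$, fixed $q$ and Haar-random $\alpha$, using Proposition 3.3. It shows that each $\mu_q^{(k)}$ is a probability measure.

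Next, any sequence with $q,g\to\infty$ has a subsequence along which $q$ converges. Proposition 5.1 supplies the assumption on expectations. Along the subsequence, both laws in Theorem 2.2 converge to the same probability measure. This proves Theorem 2.2.

The same reasoning shows that, for Haar-random $\alpha$, the law of $\Gamma_\alpha^{(k)}$ approaches $\mu_q^{(k)}$ as $g\to\infty$, uniformly in $q$. For fixed $g$, the group $\Gamma_\alpha^{(k)}$ depends only on the image of $\alpha$ in a fixed finite quotient of $\mathrm{Out}(\Pi)$, by the bound in §2.1.

In such a quotient, Frobenius classes equidistribute in their coset as $q\to\infty$, uniformly in the characteristic [KS, §9.7]. Long random words equidistribute in the image of the mapping class group. This proves Theorem 2.3. ∎

### 6.5. The corollaries

If $G\cong\Gamma_X^{(k)}$ for a curve of genus $\ge2$ over $\mathbf F_q$, then $\mu_q^{(k)}(G)>0$ by Lemma 6.2. Conversely, $\mu_q^{(k)}(G)$ takes only finitely many values as $q$ varies. So if it is positive and $q$ is large in terms of $G$, $k$ and $n$, then $G$ occurs for a positive proportion of $\mathcal F_{n,g}(q)$ in every large genus.

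*Proof of Corollary 1.1.* Let $S$ be the set of primes $\le k$. For a finite $S$-group $A$, apply Proposition 5.1 to $G=A\times\widehat{\mathbf Z}$ with every $x_j=(1,1)$, and sum over $\tau$. We get
$$\mathbf E\,\big|\mathrm{Sur}(\mathrm{Gal}(K^\sharp/K),A)\big|=|A|^{1-n}\,|H_2(A,\mathbf Z)[q-1]|+O(q^{-1/2}).$$

Take $A=\prod_\ell(\mathbf Z/\ell)^{a_\ell}\times\prod_NN^{a_N}$. We obtain the mixed moments of the $\ell$-ranks of the abelianization and of the numbers of quotients isomorphic to each $N$. They are the moments of a product of the following laws:

- type 1 with $u=n-1$, when $\ell\nmid q-1$;
- type 2 with $t=\ell^{1-n}$, when $\ell\mid q-1$;
- the Poisson law of mean $|H_2(N,\mathbf Z)[q-1]|/(|N|^n|\mathrm{Out}\,N|)$.

Apply Lemma 6.1 along subsequences on which $q$ converges, and evaluate at the origin. ∎

*Proof of Corollary 1.2.* Let $S$ be the set of primes $\le2k$, and take $q=1$. A surjection $\pi_1Y\to\mathbf Z$ gives a graded group $\Gamma$. Let $G=\Gamma^{(2k)}$, and let $\tau$ be integration over $Y$.

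Poincaré duality on $Y$ gives (O1) and (O2), as in Lemma 6.2, because $H^2(\pi_1Y,V)$ injects into $H^2(Y,V)$.

By Proposition 3.3, $\tau$ is also integration over a mapping torus whose graded group maps onto $G$. By [SW1, Theorem 1.1(3),(4)], the two manifolds give the same parity for every critical $V$. So Theorem 4.1 gives (O3), and $\mu_1^{(2k)}(G)>0$.

Hence $\mu_q^{(2k)}(G)>0$ for all primes $q$ congruent to $1$ modulo a suitable integer. For large such $q$, some curve $X$ has $\Gamma_X^{(2k)}\cong G$. By §2.1, $\pi_1X$ and $\pi_1Y$ then have the same quotients of order $\le k$. ∎
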